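# Rigidity and definability in the coarse, continuous and truth-table degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonuniform coarse degrees have no nontrivial automorphism, that the Turing degrees are first-order definable in them, and that they are biinterpretable without parameters with second-order arithmetic. The proof passes through Miller's continuous degrees. These turn out to be exactly the coarse degrees of sets that tolerate a positive error rate. They have a simple order-theoretic definition, and they too are rigid and biinterpretable with second-order arithmetic. A variant of one step proves, in ZFC, that the truth-table degrees are rigid.

## 1. Introduction

A *coarse description* of $X\subseteq\omega$ is a set that differs from $X$ on a set of density $0$. Following Hirschfeldt, Jockusch, Kuyper and Schupp [HJKS], write $X\le_{nc}Y$ if every coarse description of $Y$ computes one of $X$. Let $\mathcal D_{nc}$ be the resulting partial order of *coarse degrees*. We do not treat the uniform version of this reducibility.

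### Previous results

The Turing degrees embed naturally in $\mathcal D_{nc}$ [DI, HJKS]. We call the degrees in the image *total*. A central concern of [HJKS] is how the total degrees sit in the larger structure. That paper shows that weakly 2-random sets and 1-generic sets bound no nonzero total degree, and that sufficiently random pairs form minimal pairs. Later work on quasiminimality and minimal pairs includes [CI, AHJ, Ro]. To my knowledge, neither the automorphism group of $\mathcal D_{nc}$ nor the definability of its total degrees had been determined.

More is known for other degree structures.

- Slaman and Woodin [SW2] proved that every automorphism of the Turing degrees is induced by an arithmetical function, and that rigidity is equivalent to biinterpretability with second-order arithmetic. Using their representation theorem, OpenAI [OAI] proved rigidity in 2026.
- In the enumeration degrees, both the Turing degrees [CGLMS] and Miller's continuous degrees [Mi] are definable [AIMS].
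- Anderson [An] proved that every automorphism of the truth-table degrees is the identity on a cone. Kjos-Hanssen [KH] proved that those induced by Baire measurable functions are trivial. He obtained rigidity under AD and left it open in ZFC.

Rigidity of the Turing degrees does not settle the question for a larger structure, since an automorphism of that structure need not preserve totality.

### New results

Let $\mathcal C$ be the partial order of continuous degrees, that is, the degrees of points of the Hilbert cube.

**Theorem A.** *Each of $\mathcal D_{nc}$ and $\mathcal C$ is biinterpretable without parameters with second-order arithmetic. In particular, in each structure:*

1. *the only automorphism is the identity;*
2. *the total degrees are first-order definable without parameters;*
3. *a relation on degrees is definable without parameters if and only if the corresponding relation on representatives is definable in second-order arithmetic;*
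4. *the first-order theory is computably isomorphic to true second-order arithmetic.*

For example, the order of $\mathcal D_{nc}$ alone defines the degrees of 1-random sets, the quasiminimal degrees, and the embedded $K$-trivial degrees.

The link between the two structures is the following theorem. An *$\varepsilon$-approximation* to $X$ is a set with error rate at most $\varepsilon$ on every dyadic block (see §2).

**Theorem B.** *Every continuous degree is a coarse degree. For a set $X$ of coarse degree $\mathbf x$, the following are equivalent.*

1. *$\mathbf x$ is continuous.*
2. *For some $\varepsilon>0$, every $\varepsilon$-approximation to $X$ computes a coarse description of $X$.*
3. *Every oracle that computes an $\varepsilon$-approximation to $X$ for each $\varepsilon>0$ computes a coarse description of $X$.*
4. *In $\mathcal D_{nc}$,*
$$\forall \mathbf y\not\ge\mathbf x\ \ \exists\mathbf w\ \ \forall\mathbf z\ \ \exists\mathbf g\ge\mathbf y\ \ (\mathbf g\not\ge\mathbf w\ \text{ and }\ \mathbf x\vee\mathbf g\ge\mathbf z).$$

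**Theorem C.** *The truth-table degrees have no nontrivial automorphism.*

Sections 2–4 prove Theorem B, Sections 5–7 prove Theorem A, and Section 8 proves Theorem C independently of the rest.

The idea of recovering a real from the step frequencies of a bounded walk is taken from [OAI]. There it is applied to a single Borel function representing an automorphism. We show that no such function is needed. It suffices to have countably many candidate functions, and nearby generic points that use the same candidate. We do not use the representation theorem of [SW2] or the rigidity of the Turing degrees.

## 2. Preliminaries

Let $J_k=[2^k-1,2^{k+1}-1)$ be the $k$th *block*. For sets or strings defined on $J_k$, put $d_k(X,Y)=2^{-k}|(X\triangle Y)\cap J_k|$. By [HJKS, Lemma 5.1], $Y$ is a coarse description of $X$ if and only if $d_k(X,Y)\to0$. The set of $\varepsilon$-approximations to $X$ is
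$$\mathcal B(X,\varepsilon)=\{Y:\forall k\ d_k(X,Y)\le\varepsilon\}.$$
Every coarse description of $X$ has a finite variant in $\mathcal B(X,\varepsilon)$. Every member of $\mathcal B(X,\varepsilon)$ differs from $X$ on a set of upper density at most $2\varepsilon$.

**Compactness theorem** [HJKS, Theorem 3.7]. *Suppose that for each $\varepsilon>0$, some set that does not compute $Z$ differs from $X$ on a set of upper density at most $\varepsilon$. Then some coarse description of $X$ does not compute $Z$.*

The *spectrum* of a set $X$ is the class of oracles that compute a coarse description of $X$.

Let $\mathbb H=[0,1]^\omega$. For $x\in\mathbb H$, put $S(x)=\{(n,p,q)\in\omega\times\mathbb Q^2:p<x(n)<q\}$. An oracle *computes* $x$ if it enumerates $S(x)$. Equivalently, it computes a *name* of $x$, meaning rational approximations to all coordinates with any prescribed error. The spectrum of $x$ is the class of oracles that compute it.

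We identify coarse and continuous degrees with their spectra, ordered by reverse inclusion. Joins are then intersections. The total degree $\deg A$ has spectrum $\{D:A\le_TD\}$, which agrees with the embedding of [HJKS]. We say that $D$ *computes* $\mathbf x$ if $\mathbf x\le\deg D$. A real number has the total degree of its Dedekind cut, and every total degree contains a real in $(0,1)$.

Parts (a)–(c) of the next lemma are known. Part (a) is Selman's theorem [Se], and (c) is from [AIMS].

**Lemma 2.1.** *Let $x,y,x_0,x_1,\ldots\in\mathbb H$ have degrees $\mathbf x,\mathbf y,\mathbf x_0,\mathbf x_1,\dots$.*

(a) *If $\mathbf x\le\mathbf y$, then $S(x)=\Gamma(S(y))$ for an enumeration operator $\Gamma$; we write $x=\Gamma(y)$. If $\mathbf x_i\not\le\mathbf y$ for all $i$, then some set computes $y$ and no $x_i$.*

(b) *If $\mathbf x\not\le\mathbf y$, then $\mathbf x\not\le\mathbf y\vee\deg g$ for comeager many $g\in\mathbb R^m$.*

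(c) *If $\mathbf a$ is total and $\mathbf a\not\le\mathbf x$, then $\mathbf a\vee\mathbf x$ is total.*

(d) *There is a set $X_x$ with the same spectrum as $x$ such that every member of $\mathcal B(X_x,1/3)$ computes $x$.*

*Proof.* (a) Comeager many $N\in S(y)^\omega$ enumerate all of $S(y)$. If $\{N:W_e^N=S(x)\}$ is dense above a string $\sigma$, then
$$S(x)=\bigcup\{W_e^\tau:\sigma\subseteq\tau\in S(y)^{<\omega}\},$$
so $S(x)$ is enumeration reducible to $S(y)$. Hence, if there is no such reduction, comeager many $N$ fail to compute $x$. Both assertions follow.

(b) Let $D$ compute $y$ but not $x$. By the same argument, $S(x)$ is c.e. in $D\oplus G$ for only meager many $G\in2^\omega$. Binary expansions transfer this to $\mathbb R^m$.

(c) Let $r$ be a real of degree $\mathbf a$. Each $x(n)-r$ is irrational. So any oracle for $x$ and $r$ computes the set $\{(n,q)\in\omega\times\mathbb Q:x(n)-r>q\}$. This set together with $r$ computes $x$.

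(d) Effectively list all triples $(n_k,p_k,q_k)$ with $p_k<q_k$ rational. Let $\alpha_k$ be $(x(n_k)-p_k)/(q_k-p_k)$, truncated to $[0,1]$. Let $X_x\cap J_k$ consist of the first $\lfloor2^k\alpha_k\rfloor$ elements of $J_k$. An oracle for $x$ approximates $\alpha_k$ within $2^{-k}$, and so computes a coarse description of $X_x$.

Conversely, let $Y\in\mathcal B(X_x,1/3)$. If $Y$ contains at least half of $J_k$, then $x(n_k)>p_k$. Otherwise $x(n_k)<q_k$. Thus $Y$ computes $x$ by repeated trisection. ∎

By (d), $\mathcal C$ is a subsemilattice of $\mathcal D_{nc}$ containing the total degrees.

We use standard facts about Baire category from [Ke], including the Kuratowski–Ulam theorem and the following three.

- A Baire measurable map between Polish spaces is continuous on a comeager set.
- A Borel relation has a Baire measurable uniformization (Jankov–von Neumann).
- Given countably many meager relations on Cantor space, there is a perfect set whose tuples of distinct elements avoid all of them (Mycielski).

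## 3. A Posner–Robinson theorem for coarse descriptions

The construction in this section adapts Kumabe–Slaman forcing [SS] to oracles with errors.

**Lemma 3.1.** *Let $X_i,D_j$ $(i,j\in\omega)$ be sets such that no $D_j$ computes a member of any $\mathcal B(X_i,1/3)$. Let $W$ be a set that no $D_j$ computes, and let $Z$ be any set. Then there is $G$ such that*

(i) *$Z\le_TG\oplus Y$ for every coarse description $Y$ of any $X_i$;*

(ii) *$W\not\le_TG\oplus D_j$ for all $j$.*

*Proof.* Put $\delta=1/6$. Call a set *remote* if it lies in no $\mathcal B(X_i,\delta)$.

*Claim. Every nonempty $\Pi^0_1(D_j)$ class $P\subseteq(2^\omega)^r$ contains a tuple of remote sets.*

By the Baire category theorem, it suffices to show that each closed set $\{\vec Y\in P:Y_l\in\mathcal B(X_i,\delta)\}$ has empty interior in $P$. Otherwise it contains a nonempty $\Pi^0_1(D_j)$ class $P'$. Given $k$, search for a string $w$ on $J_k$ such that $d_k(w,Y_l)\le\delta$ for all $\vec Y\in P'$. By compactness, this condition is c.e. in $D_j$. The string $X_i\restriction J_k$ satisfies it, and any $w$ satisfying it has $d_k(w,X_i)\le2\delta$. So $D_j$ computes a member of $\mathcal B(X_i,1/3)$, a contradiction. This proves the claim.

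A *node of level $m$* is a binary string $\tau$ on $J_0\cup\dots\cup J_{m-1}$. It is *near* $Y$ if $d_k(\tau,Y)\le\delta$ for all $k<m$. The oracle $G$ will label each node with a binary string. A *finite labelling* labels the nodes below some level. An extension $g'$ of a finite labelling $g$ *avoids* a tuple $\vec Y$ if every newly labelled node near a component of $\vec Y$ gets the empty label. For fixed $g$ and $g'$, this is a clopen condition on $\vec Y$.

We maintain a finite labelling $g$ and a finite collection $\mathcal R$ of remote sets, both initially empty. Every extension of $g$ that we make will avoid the current $\mathcal R$. Stage $s=\langle e,j\rangle$ has two steps.

*Coding.* Choose a new level so high that, for each $i\le s$, the initial segment of $X_i$ of that level is near no member of $\mathcal R$. Label these initial segments with $Z\restriction s$. Give the empty label to all other new nodes up to that level.

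*Diagonalization.* Let $\vec Y^0$ list $\mathcal R\cup\{X_0,\dots,X_s\}$, and let $r$ be its length. For $n\in\omega$ and $b<2$, let $P_{n,b}$ be the class of $r$-tuples $\vec Y$ such that no extension $g'$ of $g$ avoiding $\vec Y$ has $\Phi_e^{g'\oplus D_j}(n){\downarrow}=b$. These classes are uniformly $\Pi^0_1(D_j)$.

If $\vec Y^0\notin P_{n,1-W(n)}$ for some $n$, replace $g$ by a witnessing extension. Otherwise every $P_{n,1-W(n)}$ is nonempty. Then some $P_{n,W(n)}$ is also nonempty, since otherwise $D_j$ could compute $W(n)$ by searching for the $b$ with $P_{n,b}=\emptyset$. Choose a tuple of remote sets in this class and add its components to $\mathcal R$. In either case we ensure $\Phi_e^{G\oplus D_j}\ne W$. This proves (ii).

For (i), fix $i$. From some level $m_i$ on, every node near $X_i$ is labelled with an initial segment of $Z$, possibly empty. Moreover, initial segments of $X_i$ receive arbitrarily long labels. Change $Y$ finitely so that $Y\in\mathcal B(X_i,\delta/2)$. To compute $Z(n)$, search for a node of level at least $m_i$ that is within $\delta/2$ of $Y$ on all its blocks and has a label longer than $n$. Such a node exists. Any such node is near $X_i$, so its label gives $Z(n)$. ∎

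## 4. Proof of Theorem B

**(1)⇒(4).** Given $\mathbf y\not\ge\mathbf x$, choose $D$ computing $\mathbf y$ but not $\mathbf x$, and let $\mathbf w=\deg D'$. Given $\mathbf z$, choose $Z$ computing it. Apply Lemma 3.1 to the set $X_x$ of Lemma 2.1(d), the oracle $D$, and $W=D'$. Then $\mathbf g=\deg(G\oplus D)$ is as required.

**(4)⇒(3).** Suppose that $D$ computes $\varepsilon$-approximations to $X$ for all $\varepsilon>0$, but no coarse description. Apply (4) to $\mathbf y=\deg D$ to get $\mathbf w$. Choose a total $\mathbf z=\deg Z\ge\mathbf w$, and let $\mathbf g$ be as in (4).

Let $Y$ have coarse degree $\mathbf g$. Since $\mathbf g\not\ge\mathbf z$, some coarse description $E$ of $Y$ does not compute $Z$. But $E$ computes $D$, so it computes sets arbitrarily close to $X\oplus Y$ in upper density. By the compactness theorem, some coarse description of $X\oplus Y$ does not compute $Z$. This contradicts $\mathbf x\vee\mathbf g\ge\mathbf z$.

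The implication (2)⇒(3) is trivial. It remains to derive (1) and (2) from (3). We first extract a uniform error-correction procedure.

**Lemma 4.1.** *If $X$ satisfies (3), there is $\eta>0$ such that for every $\delta>0$, some Turing functional maps $\mathcal B(X,\eta)$ into $\mathcal B(X,\delta)$.*

*Proof.* A *message* is a triple $(c,k,w)$, where $c\in\omega$ is its *channel* and $w$ is a binary string on $J_k$. Let $h$ be a finite partial function from $\omega$ to the nonnegative rationals, and let $r>0$. The message is *$(h,r)$-legal* if $c\notin\operatorname{dom}h$ or $d_k(w,X)<r\,h(c)$. Thus $h(c)=0$ closes channel $c$. An extension of a finite sequence of messages is $(h,r)$-legal if all its new messages are.

We force with conditions $(\sigma,h,a,b)$, where $\sigma$ is a finite sequence of messages and $0<a<b\le1$ are rational. The condition $(\sigma',h',a',b')$ extends it if $\sigma'$ is an $(h,b)$-legal extension of $\sigma$, $h'\supseteq h$, and $[a',b']\subseteq[a,b]$. Let $U$ be the infinite sequence of messages given by a sufficiently generic filter.

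For each rational $\varepsilon>0$, some condition in the filter has $h(c)=\varepsilon$ for some $c$. All later messages on channel $c$ are within $\varepsilon$ of $X$, and there is one for every block. So $U$ computes an $\varepsilon$-approximation. By (3), some $\Phi^U$ is a coarse description of $X$. Say that $\tau$ *settles* $k$ if $\Phi^\tau$ converges on all of $J_k$.

The conditions $(\sigma,h,a,b)$ with one of the following properties are dense.

(α) For some $k$, no $(h,b)$-legal extension of $\sigma$ settles $k$.

(β) There is a rational $s\in(0,a)$ such that, for every extension $(\sigma',h',a',b')$ of the condition and every $k$, some $(h',s)$-legal extension of $\sigma'$ settles $k$.

Indeed, given a condition, choose rationals $a<s<a_1<b$. If $(\sigma,h,a_1,b)$ fails (β) for this $s$, with witnesses $\sigma',h',k$, then $(\sigma',h',a,s)$ extends the given condition and satisfies (α).

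Since $\Phi^U$ is total, the filter contains a condition $p=(\sigma,h,a,b)$ satisfying (β) for some $s$. Put $m=(a+s)/2$. Choose $\eta>0$ such that $\eta\le(m-s)h(c)$ whenever $h(c)>0$.

Now fix a rational $\delta>0$, and choose $k_0$ with $d_k(\Phi^U,X)\le\delta$ for all $k\ge k_0$. By genericity, $p$ has an extension $(\sigma',h',a',b')$ such that $d_k(\Phi^\tau,X)\le\delta$ whenever $\tau$ is an $(h',b')$-legal extension of $\sigma'$ that settles $k\ge k_0$. Let $h^-$ extend $h$ by the value $0$ on $\operatorname{dom}h'\setminus\operatorname{dom}h$. Then $(\sigma',h^-,a,b)$ also extends $p$.

Given $Y\in\mathcal B(X,\eta)$, call a message $(c,k,w)$ *acceptable* if either $c\notin\operatorname{dom}h'$, or $c\in\operatorname{dom}h$ and $d_k(w,Y)<m\,h(c)$. This is uniformly decidable from $Y$. By the triangle inequality and the choice of $\eta$,
$$(h^-,s)\text{-legal}\ \Longrightarrow\ \text{acceptable}\ \Longrightarrow\ (h',b')\text{-legal}.$$
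For $k\ge k_0$, search for an extension $\tau$ of $\sigma'$ by acceptable messages that settles $k$, and output $\Phi^\tau\restriction J_k$. The search halts by (β) and the first implication. The output is within $\delta$ of $X$ by the second. For $k<k_0$, output $X\restriction J_k$. ∎

Lemma 4.1 and (3) together give (2), with $\varepsilon=\eta$. Next we turn error correction into a contraction, whose fixed point does not depend on the approximation used to compute it.

**Lemma 4.2.** *Let $\delta>0$ be rational, and suppose that the Turing functional $\Psi$ maps $\mathcal B(X,8\delta)$ into $\mathcal B(X,\delta)$. Then there is $z^*\in\mathbb H$ such that every member of $\mathcal B(X,\delta)$ computes $z^*$, and every oracle computing $z^*$ computes a member of $\mathcal B(X,3\delta)$.*

*Proof.* Work in $\ell^\infty$, with coordinates indexed by the pairs $(k,w)$ where $w$ is a string on $J_k$. For a set $Y$, put $\widehat Y(k,w)=d_k(Y,w)$. Then $\|\widehat Y-\widehat{Y'}\|=\sup_kd_k(Y,Y')$. On the closed ball $Q=\{z:\|z-\widehat X\|\le\delta\}$, define
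$$T(z)(k,w)=\inf_{Y\in\mathcal B(X,8\delta)}\Big[d_k(\Psi^Y,w)+\tfrac12\big(\|z-\widehat Y\|-\delta\big)^+\Big].$$
Every term is at least $\widehat X(k,w)-\delta$, and the term for $Y=X$ is at most $\widehat X(k,w)+\delta$. So $T$ maps $Q$ into $Q$. Each term is $\frac12$-Lipschitz in $z$, and hence so is $T$. Let $z^*$ be its unique fixed point. After an affine rescaling, we may regard $z^*$ as a point of $\mathbb H$.

Let $D\in\mathcal B(X,\delta)$. We show that $T$ is $D$-computable on $Q$. If $Y\notin\mathcal B(X,6\delta)$, the second summand exceeds $2\delta$, so $Y$ does not affect the infimum. Since
$$\mathcal B(X,6\delta)\subseteq\mathcal B(D,7\delta)\subseteq\mathcal B(X,8\delta),$$
we may take the infimum over $\mathcal B(D,7\delta)$.

Given $k$, compactness lets $D$ find an $m$ such that, for all $Y\in\mathcal B(D,7\delta)$, the computation of $\Psi^Y\restriction J_k$ reads only the first $m$ blocks. Replacing the later blocks of $Y$ by those of $X$ keeps $Y$ in $\mathcal B(D,7\delta)$ and does not change the first summand. It turns the second summand into
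$$\tfrac12\Big(\max_{l<m,\ w'}|z(l,w')-d_l(Y,w')|-\delta\Big)^+,$$
which is no larger than before. Thus $T(z)(k,w)$ is a minimum, over a $D$-computable finite set of strings, of computable functions of finitely many coordinates of $z$.

It follows that $D$ computes the iterates $T^n(\widehat D)$ uniformly in $n$. They converge to $z^*$ with error at most $2^{1-n}\delta$, so $D$ computes $z^*$.

Conversely, an oracle for $z^*$ can find for each $k$ a string $w$ with $z^*(k,w)<2\delta$, since $X\restriction J_k$ is one. Any such $w$ has $d_k(X,w)<3\delta$. ∎

Now assume (3), and choose a rational $\delta>0$ with $8\delta\le\eta$. Lemma 4.1 provides a functional to which Lemma 4.2 applies. Every coarse description of $X$ computes the resulting point $z^*$. Every oracle for $z^*$ computes an $\eta$-approximation, and hence a coarse description. So $X$ and $z^*$ have the same spectrum. This proves (1) and completes the proof of Theorem B. ∎

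## 5. Coding in the continuous degrees

In Sections 5 and 6, all degrees are continuous and all ideals are ideals of $\mathcal C$. Each degree has countably many predecessors, and each countable set of degrees has a total upper bound.

A *$B$-index* for $\mathbf x\le\deg B$ is an $e$ such that $\Phi_e^B$ names a point of degree $\mathbf x$. By Lemma 2.1(a), the set of $B$-indices and the order relation on them are arithmetical in $B$, uniformly.

The first lemma is the analogue of the Slaman–Woodin coding theorem [SW1].

**Lemma 5.1.** *For each $n\ge1$ there is a formula $\theta_n(\vec{\mathbf x};\vec{\mathbf p})$ whose instances define exactly the countable $n$-ary relations on $\mathcal C$. Its quantifiers, and the variables $\vec{\mathbf x}$, are bounded by the join of $\vec{\mathbf p}$.*

*Proof.* First let $\{\mathbf a_i\}$ be a nonempty countable antichain of nonzero degrees, with upper bound $\mathbf b$. List as $\mathbf x_j$ the degrees below $\mathbf b$ that are above no $\mathbf a_i$. By Lemma 2.1(a), choose $D_j$ computing $\mathbf x_j$ and no $\mathbf a_i$. Choose $Z=W$ computable from no $D_j$. Apply Lemma 3.1, representing the $\mathbf a_i$ as in Lemma 2.1(d). For $\mathbf x\le\mathbf b$ we obtain
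$$\deg Z\le\mathbf x\vee\deg G\iff\exists i\ (\mathbf a_i\le\mathbf x).$$
So the $\mathbf a_i$ are exactly the minimal solutions below $\mathbf b$ of the inequality on the left.

Now let $R=\{(\mathbf a_{i,1},\dots,\mathbf a_{i,n}):i\in\omega\}$, with all entries below $\mathbf b$. By Lemma 2.1(b) and Kuratowski–Ulam, the degrees $\mathbf g_i$ of a sufficiently generic sequence of reals satisfy
$$\mathbf g_i\not\le\mathbf b\vee\mathbf g_j\quad(i\ne j),\qquad(\mathbf a\vee\mathbf g_i)\wedge\mathbf b=\mathbf a\quad(\mathbf a\le\mathbf b).$$
The sets $A_0=\{\mathbf g_i:i\in\omega\}$ and $A_k=\{\mathbf a_{i,k}\vee\mathbf g_i:i\in\omega\}$, for $1\le k\le n$, are antichains. So they are definable as above. Then $R(\vec{\mathbf x})$ holds if and only if there are $\mathbf g\in A_0$ and $\mathbf h_k\in A_k$ with $\mathbf g\le\mathbf h_k$ and $\mathbf x_k=\mathbf h_k\wedge\mathbf b$ for all $k$.

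The empty relation is obtained from parameters making $A_0$ empty. Every instance defines a countable relation, because its variables are bounded. ∎

Say that $\vec{\mathbf p}$ *codes the sequence* $(\mathbf x_n)$ of distinct degrees if $\theta_2(\cdot,\cdot;\vec{\mathbf p})$ defines $\{(\mathbf x_n,\mathbf x_{n+1}):n\in\omega\}$. Boundedness gives two facts.

**(C1)** If $\vec{\mathbf p}$ codes $(\mathbf x_n)$ and lies in the domain of an isomorphism $f$ between ideals, then $f(\vec{\mathbf p})$ codes $(f(\mathbf x_n))$.

**(C2)** If $B$ computes parameters coding $(\mathbf x_n)$, then some sequence of $B$-indices for the $\mathbf x_n$ is arithmetical in $B$. To obtain it, start with an index for $\mathbf x_0$ and repeatedly take the least index of the successor.

The next two lemmas follow the coding method of Nerode and Shore [NS].

**Lemma 5.2.** *There are distinct degrees $\mathbf e_n$ and a nonzero total degree $\mathbf z_0$ such that, for every set $A$, some $\mathbf v\le\deg A\vee\mathbf z_0$ satisfies $A=\{n:\mathbf e_n\le\mathbf v\}$.*

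*Proof.* Let $E$ be 1-generic, with columns $E_n$. No column is computable from finitely many others. Put $\mathbf e_n=\deg E_n$ and $\mathbf z_0=\deg E'$.

We build $V\le_TA\oplus E'$. Before stage $s=\langle e,m\rangle$, we have determined the columns of $V$ below $s$ and finitely many other bits. Ask $E'$ whether two finite extensions of the determined part give different convergent values of $\Phi_e$ at some argument. If so, adopt one that disagrees with $E_m$. Then fill the rest of column $s$ by copying $E_s$ if $s\in A$, and with zeros otherwise.

If $m\in A$, then $E_m\le_TV$. If $m\notin A$ and $\Phi_e^V=E_m$, then the answer at stage $s=\langle e,m\rangle$ was negative. In that case $E_m$ is computable from the $E_n$ with $n<s$ and $n\in A$, which is impossible. So $\mathbf v=\deg V$ works. ∎

Fix a degree $\mathbf y_0$ above $\mathbf z_0$ and above parameters coding $(\mathbf e_n)$.

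**Lemma 5.3.** *Let $f$ be an isomorphism between ideals with $\mathbf y_0$ in its range, and let $Y$ compute $f^{-1}(\mathbf y_0)$. If $\deg(B\oplus Y)''\in\operatorname{dom}f$, then $f(\deg B)$ is computed by a set arithmetical in $B\oplus Y$.*

*Proof.* Let $x$ be a point of degree $f^{-1}(\mathbf z_0)$. It is noncomputable, and $Y$ computes it. Choose $B_0\le_T(B\oplus Y)''$ that is 2-generic relative to $B\oplus Y$. Then $B_1=B_0\triangle B$ is also 2-generic relative to $B\oplus Y$.

Neither $B_i$ computes $x$. For suppose $W_e^{B_i}=S(x)$. Since $S(x)\le_TY'$, some initial segment of $B_i$ has no extension that enumerates a number outside $S(x)$. This makes $S(x)$ c.e.

Hence $\mathbf z_0\not\le f(\deg B_i)$. By Lemma 2.1(c), $f(\deg B_i)\vee\mathbf z_0=\deg A_i$ for some set $A_i$. Lemma 5.2 gives $\mathbf v_i\le\deg A_i$ with
$$A_i=\{n:f^{-1}(\mathbf e_n)\le f^{-1}(\mathbf v_i)\}.$$
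The set $B_i\oplus Y$ computes $f^{-1}(\mathbf v_i)$. By (C1) and (C2), a sequence of $Y$-indices for the $f^{-1}(\mathbf e_n)$ is arithmetical in $Y$. So $A_i$ is arithmetical in $B_i\oplus Y$. Since $B\le_TB_0\oplus B_1$, the set $A_0\oplus A_1$ computes $f(\deg B)$. ∎

## 6. Local rigidity

Lemma 5.3 says that, at each real, $f$ agrees with one of countably many Borel functions. We need nearby reals that use the same function. The domain of $f$ may be countable, so we cannot find them by counting. Instead we use a category form of the symmetry argument in Cohen's first model.

Let $S_\infty$ be the Polish group of permutations of $\omega$.

**Lemma 6.1.** *Let $\gamma,\gamma':\mathbb R^\omega\to\omega^\omega$ be Baire measurable. Then the set of $(H,\sigma)\in\mathbb R^\omega\times S_\infty$ such that $\gamma(H)$ is injective and $\gamma'(H\circ\sigma)=\gamma(H)\circ\sigma$ is meager.*

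*Proof.* Let $\gamma,\gamma'$ be continuous on the comeager set $C$. The map $(H,\sigma)\mapsto(H\circ\sigma,\sigma)$ is a homeomorphism. So it suffices to consider the set $M$ of pairs as in the statement with $H,H\circ\sigma\in C$, and $M$ has the Baire property.

Suppose $M$ is comeager in a nonempty open set $O\times[s]$, where $s$ is an injection with domain $\{0,\dots,m-1\}$. Pick $(H,\sigma)\in M$ in this set. Put $i=\sigma(m)$ and $k=\gamma(H)(i)=\gamma'(H\circ\sigma)(m)$. Choose open boxes $O_1\subseteq O$ around $H$ and $O_2$ around $H\circ\sigma$ such that $\gamma(\cdot)(i)=k$ on $O_1\cap C$ and $\gamma'(\cdot)(m)=k$ on $O_2\cap C$.

Choose $N$ greater than $m$, $i$, all values of $s$, and all coordinates restricted by either box. Extend $s$ to an injection $s'$ on $\{0,\dots,N-1\}$ whose new values are at least $N$. The open set
$$\{(H',\sigma'):\sigma'\supseteq s',\ H'\in O_1,\ H'\circ\sigma'\in O_2\}$$
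is nonempty: let $H'$ agree with $H$ below $N$, and put $H'(s'(l))=H(\sigma(l))$ for $m\le l<N$. It therefore contains some $(H',\sigma')\in M$. Then
$$\gamma(H')(i)=k=\gamma'(H'\circ\sigma')(m)=\gamma(H')(\sigma'(m)).$$
Since $\sigma'(m)\ge N>i$, this contradicts injectivity. ∎

**Theorem 6.2.** *Let $\mathbf a$ be total, let $\mathbf y\ge\mathbf a\vee\mathbf y_0$, and let $\mathbf y^*$ be any degree. There is $\mathbf w\ge\mathbf a\vee\mathbf y^*$ such that every isomorphism $f$ between ideals with $\mathbf w\in\operatorname{dom}f$ and $f(\mathbf y^*)=\mathbf y$ satisfies $\mathbf a\le f(\mathbf a)$.*

*Proof.* Fix $t\in(0,1)$ of degree $\mathbf a$, and a set $Y$ computing $\mathbf a\vee\mathbf y^*$. For reals $r_1,\dots,r_n$, write
$$[r_1,\dots,r_n]=\mathbf a\vee\deg r_1\vee\dots\vee\deg r_n.$$
Fix Borel functions $F_e:\mathbb R\to\mathbb H$ such that, for each $r$, the values $F_e(r)$ include every point with a name arithmetical in $Y$ and the cut of $r$.

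Steps 1 and 2 do not depend on $f$.

**Step 1: candidate colourings.** For $H=(u_i)$ in a comeager Borel subset of $\mathbb R^\omega$, the degrees $[u_i]$ are distinct. The relation "$B$ computes parameters coding $([u_i])_i$" is Borel in $(H,B)$, because $\theta_2$ is bounded. By Lemma 5.1 and uniformization, there is a Baire measurable map $H\mapsto B_H$ that chooses such a $B$ whenever the $[u_i]$ are distinct.

Fix Baire measurable maps $\xi_j:\mathbb R^\omega\to\mathbb H^\omega$ whose values at $H$ include every sequence of points with a sequence of names arithmetical in $B_H\oplus Y$. Let $c_j(H)(i)$ be the least $e$ such that $F_e(u_i)$ has the same degree as $\xi_j(H)(i)$, or $0$ if there is none.

Given $H$ and a colouring $c\in\omega^\omega$, call $i$ *crowded* if every neighbourhood of $u_i$ contains some $u_l$ with $l\ne i$ and $c(l)=c(i)$. Define the *refinement* of $c$ as follows. A crowded $i$ gets the value $0$. Any other $i$ gets $1+\langle c(i),n\rangle$, where $n$ indexes the first rational open interval that contains $u_i$ and no other $u_l$ of the same colour.

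Refinement is a Borel operation and commutes with permuting the indices. The refinement is injective unless at least two indices are crowded. Let $\gamma_j(H)$ be the refinement of $c_j(H)$. Each $\gamma_j$ is Baire measurable.

**Step 2: a generic sequence.** Let $\Omega_1\subseteq\mathbb R$ be a comeager set on which all $F_e$ are continuous. For each choice of $F,G,K_1,K_t$ among the $F_e$, and of enumeration operators $\Gamma_1,\Gamma_t,\Delta_1,\Delta_t$, consider the system
$$K_\lambda(r+\lambda r')=\Gamma_\lambda\big(F(r),G(r')\big),\qquad F(r)=\Delta_\lambda\big(K_\lambda(r+\lambda r'),G(r')\big)\qquad(\lambda=1,t).\tag{$*$}$$
There are countably many systems, each with a Borel solution set in $\mathbb R^2$. Choose a comeager $\Omega\subseteq\Omega_1\times\mathbb R$ in which every solution set is relatively open.

Choose $H=(u_i)$ and $\sigma\in S_\infty$ with the following properties.

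- **(G1)** The $[u_i]$ are distinct, and $(H,\sigma)$ avoids the meager set of Lemma 6.1 for every pair $\gamma_j,\gamma_{j'}$.
- **(G2)** For distinct $l,i,j$ and all $\alpha\in\mathbb Z+t\mathbb Z$, we have $(u_l+\alpha(u_i-u_j),\,u_i)\in\Omega$.
- **(G3)** For distinct $l,i,j$, if $\mathbf s\le\mathbf y^*$ and $\mathbf s\le[u_l,u_i,u_j]$, then $\mathbf s\le\mathbf a$.

Each property is comeager. For (G2), this is because the maps involved are linear surjections $\mathbb R^3\to\mathbb R^2$. For (G3), apply Lemma 2.1(b) to the countably many $\mathbf s\le\mathbf y^*$. Note that (G2) puts every $u_l$ in $\Omega_1$. Set
$$\mathbf w=\deg\,(Y\oplus B_H\oplus B_{H\circ\sigma})''.$$

**Step 3: two crowded indices.** Let $f$ be as in the statement. For reals $r$ computable from $Y\oplus B_H$, put $\varphi(r)=f([r])$. By Lemma 5.3, $\varphi(r)$ is the degree of some $F_e(r)$. Let $c(i)$ be the least such $e$ for $r=u_i$.

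By (C1), the sequence $(\varphi(u_i))_i$ is coded by parameters below $f(\deg B_H)$. By Lemma 5.3 and (C2), some $\xi_j(H)$ is a sequence of points with these degrees. Thus $c=c_j(H)$. The same argument for $H\circ\sigma$ gives $c\circ\sigma=c_{j'}(H\circ\sigma)$ for some $j'$. Hence $\gamma_{j'}(H\circ\sigma)=\gamma_j(H)\circ\sigma$. By (G1), $\gamma_j(H)$ is not injective. So there are distinct indices $l,i$ that are crowded for $c$.

**Step 4: fixed reductions for two translations.** Put $v=u_l$, $u=u_i$, $F=F_{c(l)}$ and $G=F_{c(i)}$. For $\lambda=1,t$, choose $K_\lambda$ among the $F_e$ so that $K_\lambda(v+\lambda u)$ has degree $\varphi(v+\lambda u)$. We have
$$[v+\lambda u]\le[v]\vee[u],\qquad[v]\le[v+\lambda u]\vee[u].$$
Applying $f$ and Lemma 2.1(a), we obtain operators for which $(*)$ holds at $(v,u)$. Since $(v,u)\in\Omega$, it holds throughout $\Omega\cap(I\times J)$ for some open intervals $I\ni v$ and $J\ni u$.

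Since $l$ is crowded, $I$ contains infinitely many $u_m$ of colour $c(l)$. Their $F$-values have distinct degrees. So $F$ is not constant on $(I\cap\Omega_1)\setminus\{v\}$, and there are $v_L<v<v_R$ in $I\cap\Omega_1$ with $F(v_L)\ne F(v_R)$. By continuity, there are a coordinate $n$, rationals $p<q$, and $\rho>0$ such that $F(\cdot)(n)<p$ on one of the sets
$$L=\Omega_1\cap[v_L,v_L+\rho],\qquad R=\Omega_1\cap[v_R-\rho,v_R],$$
and $F(\cdot)(n)>q$ on the other.

Since $i$ is crowded, there is $u^*=u_j\in J$ with $j\ne i,l$, $c(j)=c(i)$ and $|u-u^*|<\rho$. Then $G(u^*)$ has degree $\varphi(u^*)$. From here on $u$ and $u^*$ play symmetric roles, so assume $d=u-u^*>0$. Let
$$\Lambda=\{r\in v+d(\mathbb Z+t\mathbb Z):v_L\le r\le v_R\}.$$
By (G2), $\Lambda\subseteq\Omega_1$, and $(*)$ holds at $(r,u)$ and at $(r,u^*)$ for all $r\in\Lambda$. Now $r+u=(r+d)+u^*$ and $r+tu^*=(r-td)+tu$. Therefore
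$$\begin{aligned}F(r+d)&=\Delta_1\big(\Gamma_1(F(r),G(u)),\,G(u^*)\big)&&\text{if }r,\ r+d\in\Lambda,\\ F(r-td)&=\Delta_t\big(\Gamma_t(F(r),G(u^*)),\,G(u)\big)&&\text{if }r,\ r-td\in\Lambda.\end{aligned}$$

**Step 5: recovering $t$.** Let $D$ compute $F(v)$, $G(u)$ and $G(u^*)$. We run a walk in $\Lambda$, starting at $v$. The algorithm does not know the current position $r$. It keeps only an index for $S(F(r))$ as a $D$-c.e. set.

Wait until one of $F(r)(n)>p$ and $F(r)(n)<q$ is confirmed. This certifies either $r\notin R$ or $r\notin L$. In the first case move to $r+d$, and in the second move to $r-td$. Since $d<\rho$, the new position is in $\Lambda$. The identities of Step 4 give the new index effectively.

Suppose $k$ of the first $N$ moves are to the right. Fix an integer $M\ge(v_R-v_L)/d$. Then $|k-t(N-k)|\le M$, and so
$$\left|\frac kN-\frac t{1+t}\right|\le\frac MN.$$
Thus $D$ computes $t$. As $D$ was arbitrary,
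$$\mathbf a\le\varphi(v)\vee\varphi(u)\vee\varphi(u^*)=f([v,u,u^*]).$$
So $f^{-1}(\mathbf a)\le[v,u,u^*]$. Also $f^{-1}(\mathbf a)\le\mathbf y^*$, because $\mathbf a\le\mathbf y$. By (G3), $f^{-1}(\mathbf a)\le\mathbf a$, which gives $\mathbf a\le f(\mathbf a)$. ∎

## 7. Proof of Theorem A

By Lemma 5.1, first-order formulas over $\mathcal C$ can quantify over all countable relations on $\mathcal C$. In particular, one formula says that a tuple of parameters defines a structure $(N,+,\times)$ isomorphic to standard arithmetic, since induction can be stated for all subsets of $N$.

A *code for $A\subseteq\omega$* is a tuple defining such a structure together with the subset of $N$ corresponding to $A$. Being a code is definable. So is coding the same set, since we can quantify over the isomorphism between two copies of arithmetic. Every formula of second-order arithmetic translates into a first-order formula about codes. This interprets second-order arithmetic without parameters.

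Biinterpretability means that the relation between a code and the degree of the object it codes is also definable. Consider the following property $P(A,\mathbf x)$.

> For every $\mathbf y\in\mathcal C$ there is $y^*\in\mathbb H$ such that, for every set $W$ computing $A$ and $y^*$, there is an isomorphism $f$ from the ideal below $\deg W$ onto an ideal of $\mathcal C$ with $f(\deg A)=\mathbf x$ and $f(\deg y^*)=\mathbf y$.

This is a first-order property of $\mathbf x$ and a code for $A$. The quantifiers over $y^*$ and $W$ are read in the coded arithmetic. There the ideal below $\deg W$ is presented by $W$-indices, and its order and the indices of $\deg A$ and $\deg y^*$ are arithmetically definable. The map $f$ is presented by the countable relation in $N\times\mathcal C$ that pairs each index with the image of its degree.

Identity maps witness $P(A,\deg A)$. Conversely, suppose $P(A,\mathbf x)$. Take $\mathbf y=\deg A\vee\mathbf y_0$ and obtain $y^*$. Take $W$ computing the degree $\mathbf w$ of Theorem 6.2. That theorem gives $\deg A\le\mathbf x$. Hence
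$$\deg A\ \text{ is the least }\mathbf x\text{ such that }P(A,\mathbf x).$$
So the map from codes for sets to their total degrees is definable in $\mathcal C$ without parameters. By Theorem B(4), $\mathcal C$ is definable in $\mathcal D_{nc}$ without parameters, so this map is definable there too. Its range is the class of total degrees, which proves (2).

A degree is determined by its spectrum. Thus $\mathbf x$ is the coarse degree of $X$ if and only if
$$\forall A\ \big(\mathbf x\le\deg A\iff A\text{ computes a coarse description of }X\big).$$
This is now a first-order property of $\mathbf x$ and a code for $X$. The same argument works in $\mathcal C$, using names of points. This proves biinterpretability for both structures.

An automorphism sends a code for a set to a code for the same set. It preserves the relation just defined, so it fixes every degree. This proves (1).

Both reducibilities are definable in second-order arithmetic, so formulas translate effectively in both directions. This gives (3), and (4) follows by Myhill's isomorphism theorem. ∎

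## 8. Proof of Theorem C

In this section, degrees are truth-table degrees. A *tt-functional* is a Turing functional that is total on every oracle. Such functionals are continuous, and they witness exactly the truth-table reductions. We use one published result.

**Theorem** (Anderson [An]). *For every automorphism $\pi$ of the truth-table degrees, there is a set $Z$ such that $\pi(\mathbf x)=\mathbf x$ for all $\mathbf x\ge\deg Z$.*

As in [Ma, KH], we identify $2^\omega$ with the ring $\mathbb Z_2$ of 2-adic integers and decode by translating and halving. The new step is to obtain the translations from two points of the same colour, as in §6.

Fix an automorphism $\pi$, a set $Z$ as above, some $t\in\mathbb Z_2$, and a set $S$ of degree $\pi^{-1}(\deg t)$. We show that $S\le_{tt}t$.

Put $\varphi(r)=\pi(\deg(t\oplus r))$. This map is countable-to-one, and $\varphi(r)\le\deg(t\oplus r\oplus Z)$. List as $F_e$ the continuous maps $r\mapsto\Phi(t\oplus r\oplus Z)$, for tt-functionals $\Phi$. The *colour* of $r$ is the least $e$ such that $F_e(r)$ has degree $\varphi(r)$.

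For $F,G,K_\lambda$ among the $F_e$ and tt-functionals $\Gamma_\lambda,\Delta_\lambda,\Theta$, where $\lambda$ ranges over $\{1,-1,t\}$, consider the system
$$\begin{aligned}K_\lambda(r+\lambda r')&=\Gamma_\lambda\big(F(r),G(r')\big),\\ F(r)&=\Delta_\lambda\big(K_\lambda(r+\lambda r'),G(r')\big),\\ F(r)&=\Theta\big(K_1(r+r'),K_{-1}(r-r')\big).\end{aligned}\tag{$**$}$$
Its solution set is closed. So is $\{(r,r',r''):\Phi(t\oplus r\oplus r'\oplus r'')=S\}$, for each tt-functional $\Phi$. These countably many closed sets have nowhere dense boundaries. By Mycielski's theorem, there is a perfect set $P$ such that no tuple of distinct elements of $P$ lies on any of these boundaries.

All but countably many points of $P$ are condensation points of their colour class in $P$. Choose two distinct such points $v,u$, and let $F,G$ be the functions given by their colours. Since $\varphi$ is countable-to-one, $F$ is constant on no neighbourhood of $v$.

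Choose $K_\lambda$ so that $K_\lambda(v+\lambda u)$ has degree $\varphi(v+\lambda u)$. We have
$$v+\lambda u\le_{tt}t\oplus v\oplus u,\qquad v\le_{tt}t\oplus(v+\lambda u)\oplus u,\qquad v\le_{tt}(v+u)\oplus(v-u).$$
Since $\pi$ preserves order and joins, $(**)$ holds at $(v,u)$ for suitable functionals. By the choice of $P$, it holds on all of $(v+2^l\mathbb Z_2)\times(u+2^l\mathbb Z_2)$ for some $l$.

Choose $u^*\in P\setminus\{u,v\}$ of the same colour as $u$, with $d=u-u^*\in2^l\mathbb Z_2$. Define
$$E(s)=F(v+sd)\quad(s\in\mathbb Z_2),\qquad O=F(v)\oplus G(u)\oplus G(u^*).$$
Then $O$ has degree $\pi(\deg(t\oplus v\oplus u\oplus u^*))$.

*Translation.* Use the first equation of $(**)$ at $(v+sd,u)$ and the second at $(v+(s+\lambda)d,u^*)$. This gives
$$E(s+\lambda)=\Delta_\lambda\big(\Gamma_\lambda(E(s),G(u)),\,G(u^*)\big).$$

*Halving.* Use the third equation at $(v+sd,u+sd)$, and the first at $(v+2sd,u)$ and at $(v,u)$. This gives
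$$E(s)=\Theta\big(\Gamma_1(E(2s),G(u)),\ \Gamma_{-1}(F(v),G(u))\big).$$

*Parity.* The periods of $E$ form a closed subgroup of $\mathbb Z_2$, which is either $\{0\}$ or some $2^k\mathbb Z_2$. The second alternative would make $F$ constant near $v$. So $E$ has no nonzero period. Since the nonpositive integers are dense in $\mathbb Z_2$, the continuous map $s\mapsto(E(s-m))_{m\in\omega}$ is injective. The images of the even and the odd elements are therefore disjoint compact sets. Hence a fixed finite table, applied to finitely many bits of finitely many $E(s-m)$, gives the parity of $s$. By the translation identity for $\lambda=-1$, a single tt-functional computes this parity from $E(s)\oplus O$.

We now compute $t$ from $O$. Obtain $E(t)$ from $E(0)=F(v)$ by translation. Given $E(s)$, output the parity $b$ of $s$, obtain $E(s-b)$, and halve to obtain $E((s-b)/2)$. Repeating this, starting from $s=t$, outputs the binary digits of $t$. Each digit requires finitely many applications of fixed tt-functionals, so the procedure is total on every oracle. Thus $t\le_{tt}O$.

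Applying $\pi^{-1}$, we get $S=\Phi(t\oplus v\oplus u\oplus u^*)$ for some tt-functional $\Phi$. By the choice of $P$, this equation holds on a neighbourhood of $(v,u,u^*)$. That neighbourhood contains a computable triple, so $S\le_{tt}t$.

We have shown that $\pi^{-1}(\mathbf x)\le\mathbf x$ for every automorphism $\pi$ and every degree $\mathbf x$. Applying this to both $\pi$ and $\pi^{-1}$ gives $\pi(\mathbf x)=\mathbf x$. ∎
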